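# Pathwise uniqueness for nonnegative stochastic heat equations: neither 1/2 nor 3/4 is critical

Claude

*Autonomous unpublished manuscript*

**Abstract.** We study nonnegative solutions of $\partial_tu=\frac12\partial_x^2u+u^\gamma\dot W$, where $\dot W$ is space-time white noise. Pathwise uniqueness was known for $\gamma\ge 3/4$, which is sharp for signed solutions. It was recently shown to fail at $\gamma=1/2$ for one initial function. We prove that there is $\varepsilon_*>0$ such that pathwise uniqueness holds for $\gamma>3/4-\varepsilon_*$, and fails for every $\gamma\in(0,1/2+\varepsilon_*)$ and every nonzero initial function. Both results come from the size of the boundary of the zero set.

## 1. Introduction

Let $0<\gamma<1$ and consider
$$\partial_tu=\tfrac12\partial_x^2u+u^\gamma\dot W,\qquad u\ge0,\qquad u_0=f,\qquad x\in\mathbb R. \tag{1}$$
Let $C^+_{\rm tem}$ be the set of continuous $f\ge0$ with $\sup_x e^{-\lambda|x|}f(x)<\infty$ for all $\lambda>0$. A *solution* is an adapted continuous $C^+_{\rm tem}$-valued mild solution on some filtered space carrying a white noise $W$. *Pathwise uniqueness holds for $f$* if any two solutions with the same filtration, noise and initial function $f$ coincide. For $\gamma=1/2$, (1) describes the density of super-Brownian motion.

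### Previous results

- Pathwise uniqueness holds for $\gamma>3/4$ (Mytnik and Perkins [MP]) and for $\gamma=3/4$ (Li, Xiong and Yang [LXY]). Both results allow signed solutions.
- For signed solutions it fails for all $\gamma<3/4$ (Mueller, Mytnik and Perkins [MMP1]). That paper records the nonnegative case as open.
- If a nonnegative source term is added to (1), it fails for $\gamma<1/2$ (Burdzy, Mueller and Perkins [BMP]) and for $\gamma=1/2$ (Chen [C]).
- For (1) itself, Li and Sun [LS] recently proved that it fails for $\gamma=1/2$ and $f=(1-|x|)^+$.

To my knowledge, the question for (1) was open for every $\gamma\in(0,\frac12)\cup(\frac12,\frac34)$.

### Main result

Put $\phi(x)=e^{-\sqrt{1+x^2}}$ and $\langle f,g\rangle=\int fg$.

**Theorem.** *There is $\varepsilon_*>0$ with the following properties.*

**(A)** *Let $\frac34-\varepsilon_*<\gamma\le\frac34$. Any two solutions driven by the same noise satisfy*
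$$\mathbb E\langle|u_t-v_t|,\phi\rangle\le e^{t/2}\langle|u_0-v_0|,\phi\rangle .$$
*Hence (1) has a pathwise unique strong solution for every $f\in C^+_{\rm tem}$.*

**(B)** *Let $0<\gamma<\frac12+\varepsilon_*$. Pathwise uniqueness fails for every nonzero $f\in C^+_{\rm tem}$.*

Thus nonnegativity strictly lowers the exponent $3/4$, but not as far as the Yamada–Watanabe exponent $1/2$. The constant $\varepsilon_*$ is not explicit, and I do not prove that there is only one transition between the two regimes.

### Method

Hughes [H] suggested that the boundary of the zero set should bear on pathwise uniqueness. Set
$$a=\frac1{2(1-\gamma)},\qquad b=a+1 .$$
Equation (1) is invariant under translations and under the scaling $u\mapsto r^{-a}u(r^2t,rx)$. A boundary region of width $r$ therefore has natural height $r^a$ and mass $r^b$.

For (A), we use the short-time linear comparison method of [LXY], truncating according to the size of the solutions. The error then comes only from the boundary. We show that the boundary occupies a polynomially small fraction of space.

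For (B), we compare solutions driven by correlated noises, in the spirit of Tsirelson [T]. The boundary produces many small isolated islands. An island that dies under one noise and survives under the other shifts the extinction time of the whole solution. This gives a renormalization inequality that no measurable function of the noise can satisfy. At $\gamma=1/2$ we use the boundary exponent of [MMP2, H]. Li and Sun also use that exponent, within a different argument. We do not use their theorem.

## 2. General estimates

Write $P_t,p_t$ for the heat semigroup and kernel, $f(I)=\int_If$, and $\|\cdot\|_{(n)}$ for the norm of $L^n(\mathbb P)$.

We use the following standard facts [S]. Solutions exist, satisfy the weak form of (1), and have moments of all orders growing subexponentially in $x$. Also $\mathbb Eu_t=P_tf$. Given the past at a stopping time, the future of a solution is again a solution, so all our estimates apply conditionally. In particular, $0$ is absorbing.

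For $0\le q\le2$,
$$\int p_\tau(x-y)^2(P_sf(y))^q\,dy\le\Big(\frac{s+\tau}{s\tau}\Big)^{1/2}(P_{s+\tau}f(x))^q. \tag{2}$$
For $q=2$ this holds because $p_\tau(x-y)P_sf(y)/P_{s+\tau}f(x)$ is a mixture of Brownian bridge densities (compare [CD]). The case $q=0$ is clear, and Hölder's inequality gives the rest.

Let $\mathcal KH(t,x)=\int_0^t\!\int p_{t-s}(x-y)^2H(s,y)\,dy\,ds$. Since $p_t^2=(4\pi t)^{-1/2}p_{t/2}$, the kernel of $\mathcal K^j$ is at most $C^jt^{(j-1)/2}\Gamma(j/2)^{-1}p_t^2$. So on bounded time intervals $\mathcal K^2\le C\mathcal K$, and for nonnegative functions of at most exponential growth,
$$H\le H_0+C\mathcal KH\quad\Longrightarrow\quad H\le H_0+C'\mathcal KH_0. \tag{3}$$

**Lemma 1.** *Let $n\ge\max(2,1/\gamma)$ and $0<t_0<t_1$. For $t\le t_1$ and $m=P_tf(x)$,*
$$\|u_t(x)\|_{(n)}\le C(m+m^{1/n}),\qquad \|u_t(x)-m\|_{(n)}\le Ct^{1/4}(1+m^\gamma). \tag{4}$$
*For $z,z'\in[t_0,t_1]\times[x-3,x+3]$ and $\mu=P_{3t_1}f(x)$,*
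$$\|u(z)-u(z')\|_{(n)}\le C|z-z'|^{1/8}(\mu+\mu^{1/n}). \tag{5}$$
*The constants depend only on $n,t_0,t_1$.*

*Proof.* Since $u^{n\gamma}\le u^n+u$, the Burkholder and Minkowski inequalities give
$$\|u\|_{(n)}^2\le2(Pf)^2+C\mathcal K\big[\|u\|_{(n)}^2+(Pf)^{2/n}\big].$$
Now (2) and (3) give the first bound in (4). It implies $\|u^\gamma\|_{(n)}^2\le C(1+(Pf)^{2\gamma})$, and (2) gives the second.

For (5), use $\|u^\gamma\|_{(n)}^2\le C((Pf)^2+(Pf)^{2/n})$ and, for $\tau\le\tau'\le t_1$,
$$|p_\tau(y)-p_{\tau'}(y')|\le C(|\tau-\tau'|+|y-y'|)^{1/8}\tau^{-1/8}\big(p_{2\tau}(y)+p_{2\tau'}(y')\big).$$
Apply (2) with $2\tau$ in place of $\tau$. The resulting singularity $s^{-1/2}(t-s)^{-3/4}$ is integrable. Finally, $Pf$ and its first derivatives are bounded by $C\mu$ on $[t_0,2t_1]\times[x-3,x+3]$. ∎

**Lemma 2.** *Let $k\ge0$ be bounded with compact support, and let $h\le1$. There is $\mathbb Q\ll\mathbb P$ under which $u$ solves (1) on $[0,h]$ with the extra drift $-ku/h$. Its relative entropy is at most $Ch^{-2}\int_0^h\langle k^2,(1+P_tf)^2\rangle dt$. Moreover $\operatorname{Var}_{\mathbb Q}u_h(x)\le C\sqrt h\,(1+P_hf(x))^2$ and, for a Brownian motion $\omega$,*
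$$\mathbb E_{\mathbb Q}\langle u_h,\psi\rangle=\int f(z)\,E_z\Big[e^{-h^{-1}\int_0^hk(\omega_t)dt}\,\psi(\omega_h)\Big]dz. \tag{6}$$

*Proof.* Apply Girsanov's theorem with the shift $ku^{1-\gamma}/h$, up to localizing times. The added drift is nonpositive, so the proof of the first bound in (4) still applies. This bounds the entropies as stated, which makes the densities uniformly integrable. The remaining claims follow from the mild equation with the killed heat kernel, which is at most $p_t$. ∎

### Zooming in on a point

Fix $(t,x)$. For $s\ge s_0:=-\log t$, put
$$g_s(y)=e^{as/2}u(t-e^{-s},x+e^{-s/2}y),\qquad m_s=\langle g_s,p_1\rangle,\qquad w_s=\langle g_s,\phi\rangle .$$
Write $\mathbb E_s,\mathbb P_s$ for conditioning on $\mathcal F_{t-e^{-s}}$. We have $e^{-as/2}m_s=\mathbb E_su_t(x)$. By scaling and (4), for $s'\ge s$ the variable $M=e^{-a(s'-s)/2}m_{s'}$ satisfies
$$\mathbb E_sM=m_s,\qquad \mathbb E_s|M-m_s|^n\le C_n(1+m_s^\gamma)^n. \tag{7}$$
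This also holds at stopping times, and for $M=e^{as/2}u_t(x)$.

## 3. Proof of (A)

In this section $\gamma\in[2/3,3/4]$, so $a\in[3/2,2]$. The next lemma says that a point is rarely both close to some mass and itself of small density.

**Lemma 3.** *There are $\delta\in(0,1)$ and $C$, independent of $\gamma$, such that for every solution, every $(t,x)$ and $s=s_0+S$,*
$$\mathbb E\min\Big\{\sqrt{w_s},\ \mathbb P_s\big(u_t(x)\le e^{-as/2}\big)\Big\}\le Ce^{-\delta S}+e^{-2S}\sqrt{w_{s_0}} .$$

*Proof. Step 1: scales where $m$ is small.* By the weak form of (1), $w$ has quadratic variation rate $\langle g^{2\gamma},\phi^2\rangle$ and drift
$$\big\langle g,\tfrac12\phi''+\tfrac12(y\phi)'+\tfrac a2\phi\big\rangle\le\big\langle g,(3-|y|/2)\phi\big\rangle .$$
While $w>0$, let $\nu$ be the probability measure with density $g\phi/w$. The drift of $\sqrt w$, divided by $\sqrt w$, is at most
$$\tfrac32-\tfrac14\int|y|\,d\nu-\tfrac18w^{-2}\langle g^{2\gamma},\phi^2\rangle. \tag{8}$$
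If $\int|y|\,d\nu\ge30$, this is at most $-6$. Otherwise $\nu([-60,60])\ge1/2$. Then $m\ge cw$, and $\langle g^{2\gamma},\phi^2\rangle\ge cw^{2\gamma}$ by Jensen's inequality. Since $2\gamma-2\le-1/2$, there is a universal $m_*>0$ such that (8) is at most $-6$ whenever $m<m_*$.

Let $O$ be the Lebesgue measure of the set of times in $[s_0,s]$ at which $m\ge m_*$. Localization and Fatou's lemma give $\mathbb E[\sqrt{w_s}\,e^{6(S-O)-3O/2}]\le\sqrt{w_{s_0}}$. Hence
$$\mathbb E[\sqrt{w_s};\,O\le S/2]\le e^{-2S}\sqrt{w_{s_0}}. \tag{9}$$

*Step 2: scales where $m$ is not small.* Let $\psi(m)=\min\{1,(m/m_*)^{-\beta}\}$. Suppose that $z=m_\sigma/m_*\ge1$ at a stopping time $\sigma$. Let $\sigma'\ge\sigma+\Lambda$ be known at time $\sigma$. The variance in (7) is at most $Cm_\sigma^{3/2}$, so Cantelli's inequality gives $\mathbb P_\sigma(M\le m_\sigma/2)\le(1+c\sqrt z)^{-1}$. Therefore
$$\frac{\mathbb E_\sigma\psi(m_{\sigma'})}{\psi(m_\sigma)}\le\frac{z^\beta}{1+c\sqrt z}+\big(e^{\Lambda/2}/2\big)^{-\beta}.$$
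Choose $\beta\in(0,1/2]$ small and then $\Lambda$ large, so that the right side is at most some $\theta<1$ for all $z\ge1$.

Let $\sigma_1$ be the first time at which $m\ge m_*$, and let $\sigma_{j+1}$ be the first such time in $[\sigma_j+\Lambda,\infty)$. Then $\psi(m_{\sigma_{j+1}})\le\psi(m_{\sigma_j+\Lambda})$, so $\mathbb E[\psi(m_{\sigma_j});\sigma_j<\infty]\le\theta^{j-1}$. If $O>S/2$ and $j=\lfloor S/(2\Lambda)\rfloor\ge1$, then $\sigma_j\le s-\Lambda$. Thus
$$\mathbb E[\psi(m_s);\,O>S/2]\le\theta^{\lfloor S/(2\Lambda)\rfloor}. \tag{10}$$
By (7), $\mathbb P_s(u_t(x)\le e^{-as/2})\le C\min(1,m_s^{-1/2})\le C\psi(m_s)$. Now combine (9) and (10). ∎

We use [LXY, Proposition 2.1]: for bounded predictable $\xi$, the equation $\partial_tZ=\frac12\partial_x^2Z+\xi Z\dot W$ is well posed in $L^2(\mathbb P\otimes\phi\,dx)$ and preserves nonnegativity. By linearity, $\mathbb E[\,|Z_{t+h}|\mid\mathcal F_t]\le P_h|Z_t|$.

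Let $u,v$ be solutions with the same noise, and put $D=u-v$. Fix $t$, and divide $[0,t]$ into intervals $[t_k,t_{k+1}]$ of length $r^2<1$. Set
$$\xi=\frac{u^\gamma-v^\gamma}{u-v}\,\mathbf 1\{u\vee v>r^a,\ u\ne v\},\qquad\text{so that}\quad 0\le\xi\le r^{-1/2}.$$
On $[t_k,t_{k+1}]$, let $Z$ solve the linear equation from $D_{t_k}$, and put $\Xi^k=D-Z$. Since $P_h\phi\le e^{h/2}\phi$,
$$\mathbb E\langle|D_t|,\phi\rangle\le e^{t/2}\Big(\langle|D_0|,\phi\rangle+\sum_k\mathbb E\langle|\Xi^k_{t_{k+1}}|,\phi\rangle\Big). \tag{11}$$

Fix $k$ and $x$. Rescale by $r$ around $(t_k,x)$, and mark rescaled objects with hats. Then $\hat\Xi$ starts from zero and has noise coefficient $\hat\xi\hat\Xi+G$, where $|\hat\xi|\le1$ and $|G|\le\mathbf 1\{\hat u\vee\hat v\le1\}$. Put $m^u=P_1\hat u_0(0)$ and $m^v=P_1\hat v_0(0)$. The bound on $Z$ and (3) give, respectively,
$$\mathbb E\big[|\hat\Xi_1(0)|\,\big|\,\mathcal F_{t_k}\big]\le2(m^u+m^v),\qquad \mathbb E\big[\hat\Xi_1(0)^2\,\big|\,\mathcal F_{t_k}\big]\le CH,$$
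where
$$H=\int_0^1\!\!\int p_{1-\tau}(y)^2\,\mathbb P\big(\hat u_\tau(y)\vee\hat v_\tau(y)\le1\,\big|\,\mathcal F_{t_k}\big)\,dy\,d\tau\le1 .$$
Since $\min(m,\sqrt H)^3\le(1\wedge m)H$,
$$\mathbb E|\hat\Xi_1(0)|\le C\big(\mathbb E[(1\wedge m^u)H]+\mathbb E[(1\wedge m^v)H]\big)^{1/3}. \tag{12}$$

Suppose $t_k\ge r$. Given $(\tau,y)$, zoom in on $(t_k+r^2\tau,\,x+ry)$ and take $e^{-s}=r^2$. The conditioning time of $\mathbb E_s$ is at most $t_k$, and
$$\mathbb E_sm^u=P_{2-\tau}g_s(-y)\le Ce^{|y|}w_s .$$
Also $S\ge\log(1/r)$ and $w_{s_0}\le Cr^{-1}e^{|x|+|y|}$, where $C$ now depends on $t$ and the initial data. Lemma 3 gives
$$\mathbb E\big[(1\wedge m^u)\mathbf 1\{\hat u_\tau(y)\le1\}\big]\le Cr^\delta e^{|x|+2|y|}.$$
The same holds for $v$. Integrating against $p_{1-\tau}(y)^2$ and using (12), we get
$$\mathbb E|\Xi^k_{t_{k+1}}(x)|\le Cr^{a+\delta/3}e^{|x|/3}.$$

For the $O(1/r)$ indices with $t_k<r$, (12) gives the bound $Cr^a$. So the sum in (11) is at most $C(r^{a-1}+r^{a-2+\delta/3})$. It tends to zero with $r$ if $a>2-\delta/3$. As $\delta$ does not depend on $\gamma$, this covers an interval $(3/4-\varepsilon_*,3/4]$. Strong existence follows from the Yamada–Watanabe theorem [K]. ∎

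## 4. Extinction and islands

In this section $\gamma\le1/2$, so $3/2<b\le2$. No uniqueness is assumed.

**Lemma 4.** *Every solution satisfies*
$$\mathbb P\big(u\not\equiv0\text{ on }[t,2t]\times[x-\sqrt t,x+\sqrt t]\big)\le Ct^{-a/2}P_{6t}f(x). \tag{13}$$
*If $f$ is integrable, then $\|u_t\|_1$ is a martingale, and*
$$\mathbb P(u_t\ne0)\le C\|f\|_1t^{-b/2},\qquad \operatorname{Var}\|u_t\|_1\le C\|f\|_1t^{b/2}. \tag{14}$$

*Proof.* We compare with super-Brownian motion, as in [S]. By scaling, take $t=1$ and $x=0$. Put $Q=[1,2]\times[-1,1]$, and assume $\mu=P_6f(0)\le1$. Let $\tau$ be the first time in $[1/2,\infty)$ at which $\sup_{[-3,3]}u\ge1$. Lemma 1 with large $n$ and Kolmogorov's criterion give $\mathbb P(\tau\le2)\le C\mu$.

Take a smooth $\Upsilon\ge0$ with zero set $Q$, and a smooth $\chi$ with $\mathbf 1_{[-2,2]}\le\chi\le\mathbf 1_{[-3,3]}$. Put $V=K\chi(x)(\Upsilon+\epsilon)^{-2}$. For $K$ large and all $\epsilon\in(0,1)$,
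$$\partial_tV+\tfrac12V''-\tfrac12V^2+\epsilon^{-4}\mathbf 1_Q\le C\mathbf 1_{[-3,3]}\qquad\text{on }[\tfrac12,2]\times\mathbb R .$$
Indeed, for $|x|\le2$ the derivative terms are at most $CK(\Upsilon+\epsilon)^{-4}$, and elsewhere all terms are bounded.

Before $\tau$ we have $u^{2\gamma}\ge u$ on $[-3,3]$. So, by Itô's formula,
$$1-\exp\Big(-\langle u_t,V_t\rangle-\epsilon^{-4}\int_{1/2}^t\!\int\mathbf 1_Qu\Big)$$
has drift at most $Cu_t([-3,3])$ before $\tau$. Its mean at time $2\wedge\tau$ is therefore at most $C\mu$. Letting $\epsilon\downarrow0$ proves (13).

Summing (13) over $x\in\sqrt t\,\mathbb Z$ gives the first bound in (14). Integrating it gives $\mathbb E\operatorname{Leb}\{u_t>0\}\le C\|f\|_1t^{-a/2}$. Since $a(1-2\gamma)=1-a$, Hölder's inequality yields $\mathbb E\int u_t^{2\gamma}\le C\|f\|_1t^{(a-1)/2}$. This is the expected quadratic variation rate of the total mass. Integrating in $t$ finishes the proof. ∎

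Next we show that a moderate profile can shed a small isolated piece. For $A\ge1$, put
$$\mathcal G_A=\{f:\langle f,p_1\rangle\le A,\ f([-A,A])\ge1/A\},\qquad \Gamma=\{A+3\le|y|\le A+5\}.$$

**Lemma 5.** *There is $c=c(A,\gamma)>0$ such that, for $f\in\mathcal G_A$ and $\ell\le c$,*
$$\int_0^1\mathbb P\Big(u_t=0\text{ on }\Gamma,\ \ \tfrac12\ell^b<u_t([-A-4,A+4])<2\ell^b\Big)dt\ge c\,\ell^{2b}.$$

*Proof.* Suppose $\langle f,e^{-y^2}\rangle\le K$ and $\chi\in C_c^\infty$. For a stopping time $\sigma\le1/10$ and $h\le1/10$,
$$\mathbb E\sup_{t\le h}|\langle u_{\sigma+t}-u_\sigma,\chi\rangle|\le C_{K,\chi}\sqrt h. \tag{15}$$
This follows from the weak form, because $u^{2\gamma}\le1+u$ and the martingale $\langle u_t,p_{1/2-t}\rangle$ controls local masses.

*Step 1: prepared initial data.* Let $I=[-A-2,A+2]$, and suppose first that
$$\mu_0\le f(I)\le\mu_1,\qquad\int_{I^c}fe^{-y^2}dy\le\epsilon. \tag{16}$$
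Take $t_0<t_1=1/100$ and a smooth $\chi$ with $\mathbf 1_{[-A-3,A+3]}\le\chi\le\mathbf 1_{[-A-4,A+4]}$. Consider the event
$$u\equiv0\text{ on }[t_0,2t_1]\times\Gamma,\qquad\langle u_{t_0},\chi\rangle\ge\mu_0/2,\qquad\langle u_{t_1},\chi\rangle=0 .$$
Apply (13) to dyadic boxes covering $[t_0,2t_1]\times\Gamma$ and $\{t_1\}\times\operatorname{supp}\chi$, and use (15). The event fails with probability at most
$$C\mu_1+C(t_0)\epsilon+C\sqrt{t_0}/\mu_0 .$$
The first constant does not depend on $t_0$, because $I$ and $\Gamma$ are at distance $1$.

Fix $\mu_1$ small. For any $\mu_0>0$, we can then choose $t_0$ and $\epsilon$ to make the bound less than $1/4$. On the event, if $\ell^b<\mu_0/2$, the process $\langle u_t,\chi\rangle$ hits $\ell^b$ during $[t_0,t_1]$. Applying (15) at the hitting time with $h=c\ell^{2b}$ proves the conclusion for data satisfying (16), using only times $t\le2t_1$.

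*Step 2: preparation.* Let $f\in\mathcal G_A$. Apply Lemma 2 with $k=\alpha$ on $[-A-1,A+1]$, with $k=\beta>\alpha$ on the rest of $[-\beta,\beta]$, and with $k=0$ elsewhere. The right side of (6) is at most $CA\sup_ze^{z^2/2}E_z[\cdots]$. So as $h\downarrow0$, uniformly on $\mathcal G_A$,
$$\mathbb E_{\mathbb Q}u_h(I)\le Ce^{-\alpha}+o(1),\qquad\mathbb E_{\mathbb Q}\int_{I^c}u_he^{-y^2}dy\le C\big(e^{-\beta}+e^{-(\beta-1)^2/4}\big)+o(1).$$
Take a smooth $\chi_0$ with $\mathbf 1_{[-A,A]}\le\chi_0\le\mathbf 1_{[-A-1,A+1]}$. As in (15), $e^{\alpha t/h}\langle u_t,\chi_0\rangle$ changes by $O(e^\alpha\sqrt h)$ in $\mathbb Q$-mean over $[0,h]$.

Choose, in this order, $\alpha$ large, $\mu_0=e^{-\alpha}/(2A)$, $\epsilon$ as in Step 1, $\beta$ large and $h$ small. Then the event $E$ that $u_h$ satisfies (16) has $\mathbb Q(E)\ge1/2$.

The relative entropy is bounded uniformly on $\mathcal G_A$, since $\int_{-\beta}^\beta(P_tf)^2\le Ct^{-1/2}$ for $t\le h$. The entropy inequality $\mathbb Q(E)\log(1/\mathbb P(E))\le\operatorname{Ent}(\mathbb Q|\mathbb P)+\log2$ gives $\mathbb P(E)\ge c$. Now apply Step 1 from time $h$. ∎

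### Counting islands

We need one result on super-Brownian motion. Let $\mathbb N_0$ be its canonical measure. By [H, Theorems 1.1 and 1.5(a)], which build on [MMP2], there is $\lambda_0\in(1/2,1)$ with
$$\lim_{\lambda\to\infty}\lambda^{2\lambda_0}\,\mathbb N_0\Big(\int u_1(x)e^{-\lambda u_1(x)}dx\Big)\in(0,\infty). \tag{17}$$
Put $d=2-2\lambda_0$ if $\gamma=1/2$, and $d=0$ if $\gamma<1/2$. In both cases
$$\varkappa:=2+d-b\in(0,1).$$
The positivity of $\varkappa$ is what drives (B).

Fix $\eta=\varkappa/100$. For small $r$, let $L=r^{-3\eta}$. Let $\mathcal D$ be the set of continuous $f\ge0$ supported in $[-L,L]$ with $\frac14\le\|f\|_1\le4$.

An *island* of a function $f$ is an open interval $J$ such that:

- its length is less than $Lr$;
- $\frac12r^b<f(J)<2r^b$;
- the mass of $f$ within distance $r^{1-\eta}$ of $\partial J$ is less than $r^{20}$.

Let $N(f)$ be the largest number of disjoint islands. It is lower semicontinuous on $L^1$, and $N(f)\le2\|f\|_1r^{-2}$.

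**Proposition 6.** *There is $B\ge8$ such that, for all small $r$, every solution started in $\mathcal D$ satisfies*
$$\int_0^1\mathbb E\big[N(u_t);\,\|u_t\|_1<B\big]dt\ge r^{-d+11\eta}.$$
*For $\gamma=1/2$, this also holds for super-Brownian motion started from a measure with the same support and mass constraints.*

*Proof.* Fix $t\in[1/2,1]$. Let $j_*=\lfloor\eta\log(1/r)\rfloor$, $R_j=r^{1-2\eta}e^{-j}$ and $R=R_{j_*}$, so that $r^{1-\eta}\le R\le e\,r^{1-\eta}$. For the zoom at $(t,x)$, write $g_j,m_j,w_j,\mathbb E_j$ for the objects at $e^{-s}=R_j^2$. Define
$$\mathcal B_x=\{w_{j_*}\ge r,\ m_{j_*}\le\log^2(1/r)\}.$$

*Step 1: there are many boundary points.* We claim that
$$\int_{-2L}^{2L}\mathbb P\big(\mathcal B_x,\ \|u_t\|_1\le B-2\big)dx\ge cr^{1-d}. \tag{18}$$

Let $\gamma<1/2$. By (14) and the Paley–Zygmund and Markov inequalities, for large $B$ the event $\{\|u_{t-R^2}\|_1\ge1/8,\ \|u_t\|_1\le B-2\}$ has probability at least $c$. On it, the function $m(x)=R^{-a}P_{R^2}u_{t-R^2}(x)$ has integral at least $R^{-a}/8\gg L$. Since $\mathbb Eu=Pf$, the integral and supremum of $m$ over $|x|\ge3L/2$ tend to zero in mean. So, with probability at least $c/2$, there is also a largest $x_0$ with $m(x_0)=1$, and $|x_0|\le3L/2$. Then $\mathcal B_x$ holds for all $x\in[x_0,x_0+R]$, which gives (18).

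Let $\gamma=1/2$ and $\lambda=1/R$. Let $V^{\lambda,\vartheta}$ solve $\partial_tV=\frac12V''-\frac12V^2$ with $V_0=\lambda\delta_x+\vartheta$. Laplace duality [P] gives
$$\mathbb E\big[u_t(x)e^{-\lambda u_t(x)-\vartheta\|u_t\|_1}\big]=\langle f,\partial_\lambda V_t^{\lambda,\vartheta}\rangle\, e^{-\langle f,V_t^{\lambda,\vartheta}\rangle}. \tag{19}$$
For $\vartheta=0$, the integral of (19) over $x$ is at least $c\lambda^{-2\lambda_0}$, by (17), scaling and $V^{\lambda,0}_t\le2/t$.

We have $V^{\lambda,1}\le V^{\lambda,0}+1$, and $\partial_\lambda V$ solves the heat equation with killing rate $V$. So (19) at $\vartheta=1$ is at least $e^{-5}$ times its value at $\vartheta=0$. Since $e^{-\|u_t\|_1}\le e^{-6}+\mathbf 1\{\|u_t\|_1\le6\}$, it follows that
$$\int\mathbb E\big[\lambda u_t(x)e^{-\lambda u_t(x)};\,\|u_t\|_1\le6\big]dx\ge cR^{1-d}.$$
The region $|x|>2L$ is negligible. Also
$$\mathbb E_{j_*}\big[\lambda u_t(x)e^{-\lambda u_t(x)}\big]\le\min(Cw_{j_*},\,e^{-cm_{j_*}}).$$
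The second bound uses $ze^{-z}\le e^{-z/2}$, scaling, and the Feynman–Kac bound $V_1^{1/2,0}\ge cp_1(\cdot-x)$. So the complement of $\mathcal B_x$ contributes $O(Lr)=o(r^{1-d})$, and (18) follows.

*Step 2: a boundary point has a moderate scale.* We claim that, for large $A$ and small $r$,
$$\mathbb P\big(\mathcal B_x,\ g_j\notin\mathcal G_A\text{ for all }j<j_*\big)\le r^{10}. \tag{20}$$
Fix $\epsilon\in(0,1)$ and let $\psi(m)=\min\{1,(m/A)^{-k}\}$. By (7) with $n=2k$, on $\{m_j>A\}$,
$$\mathbb E_j\psi(m_{j+1})\le\big(e^{-ak/2}+C_kA^{-k}\big)\psi(m_j)\le\epsilon\,\psi(m_j),$$
provided $k$ and then $A$ are large. On $\{m_j\le A\}$ we have $\psi(m_{j+1})\le1=\psi(m_j)$. So the probability that $\mathcal B_x$ holds and $m_j>A$ for at least half of the indices is at most $\epsilon^{j_*/2}\log^{2k}(1/r)$.

Next, $w_{j+1}=e^b\int v(y)\phi(ey)\,dy$, where $v$ is a solution from $g_j$ at time $1-e^{-2}$. Let $I_i$ be the unit interval centered at $i\in\mathbb Z$. By Cauchy–Schwarz and (13), $\mathbb E_j\sqrt{v(I_i)}\le CP_6g_j(i)$. Summing over $i$, or using Jensen's inequality instead, we get
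$$\mathbb E_j\sqrt{w_{j+1}}\le C\min(z,\sqrt z),\qquad z:=\langle g_j,e^{-4|y|/3}\rangle\le Cw_j .$$
This is always at most $C\sqrt{w_j}$. If $g_j([-A,A])<1/A$, then $z\le1/A+Ce^{-A/3}w_j$. Treating $w_j\le A^{-1/2}$ and $w_j>A^{-1/2}$ separately gives, for large $A$,
$$\mathbb E_j\sqrt{w_{j+1}}\le CA^{-1/4}\sqrt{w_j}\le\epsilon\sqrt{w_j}.$$
Since $\mathbb Ew_0\le C/r$, the probability that $\mathcal B_x$ holds and $g_j([-A,A])<1/A$ for at least half of the indices is at most $r^{-1}C^{j_*+1}\epsilon^{j_*/2}$. Choosing $\epsilon$ small in terms of $\eta$ proves (20).

*Step 3: moderate scales produce islands.* By (14), the total mass changes by at least $1$ between two given times at most $R_0^2$ apart with probability at most $CR_0^b$. Since $Lj_*R_0^b=o(r)$, (18) and (20) give
$$\sum_{j<j_*}\int\mathbb P\big(g_j\in\mathcal G_A,\ \|u_{t-R_j^2}\|_1\le B-1\big)dx\ge cr^{1-d}.$$
On each of these events, apply Lemma 5 with $\ell=r/R_j\in[r^{2\eta},r^\eta]$. At a uniformly chosen time in $[t-R_j^2,t]$, with conditional probability at least $cr^{8\eta}$, there is an island inside $[x-CR_0,x+CR_0]$ and the total mass is less than $B$.

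For any profile, the set of $x$ having such an island has measure at most $C'R_0N$. This is because every such island meets a member of a maximal disjoint family of them. Integrating over $t\in[1/2,1]$ bounds the integral in the proposition below by
$$\frac{c\,r^{1-d+8\eta}}{j_*R_0}\ge r^{-d+11\eta}.\qquad∎$$

## 5. Uniqueness for one initial function gives a flow

Let $u^{f,\epsilon}(W)$ solve the equation with the Lipschitz coefficient $z^\gamma\wedge(z/\epsilon)$. Scaling only changes $\epsilon$. By the comparison principle [S],
$$\mathbb E|u_t^{f,\epsilon}-u_t^{g,\epsilon}|\le P_t|f-g|. \tag{21}$$
As $\epsilon\downarrow0$ these processes are tight, and their limit points, taken jointly with $W$, solve (1).

**Proposition 7.** *Let $0<\gamma<1$, and suppose pathwise uniqueness holds for one nonzero $f_0$. Then, for every $f\in C^+_{\rm tem}$, $u^{f,\epsilon}(W)$ converges in probability to a solution $u^f(W)$. These solutions have the following properties.*

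**(F1)** *They commute with translations and scaling, and $u^f_{s+\cdot}$ is the solution from $u_s^f$ driven by the shifted noise.*

**(F2)** *The function $\Pi(f)=\mathbb P(u_t^f\ne0)$ is increasing, and for $f,g,h\ge0$,*
$$\Pi(f+h+g)-\Pi(f+h)\le\Pi(f+g)-\Pi(f).$$

**(F3)** *Let $J_0,\dots,J_N$ be disjoint finite unions of open intervals, with Dirichlet heat semigroups $P^{J_i}$. Let $f$ be integrable, let $0\le g_i\le f\mathbf 1_{J_i}$, and let $W_i$ be a white noise equal to $W$ on $J_i$. Then*
$$\mathbb E\Big\|u_t^f(W)-\sum_iu_t^{g_i}(W_i)\Big\|_1\le2\Big(\|f\|_1-\sum_i\|P_t^{J_i}g_i\|_1\Big).$$

*Proof.* Let $\mathcal U$ be the set of $f$ for which convergence holds. Equivalently, for every $t$,
$$\Delta_{\epsilon,\epsilon'}(f):=\mathbb E\langle|u_t^{f,\epsilon}-u_t^{f,\epsilon'}|,\phi\rangle\to0\qquad(\epsilon,\epsilon'\downarrow0).$$
The Gyöngy–Krylov criterion [GK] gives $f_0\in\mathcal U$. The set $\mathcal U$ is invariant under translations and scaling. By (21), the functions $\Delta_{\epsilon,\epsilon'}$ are uniformly Lipschitz for the norm of $L^1(\phi\,dx)$. So $\mathcal U$ is closed in $C^+_{\rm tem}$ for that norm.

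The Markov property and (21) give $\mathbb E\Delta_{\epsilon,\epsilon'}(u_h^{f_0})\to0$. By the uniform Lipschitz bound, $\mathcal U$ contains the support of the law of $u_h^{f_0}$. For continuous compactly supported $k\ge0$, Lemma 2 shows that these supports come arbitrarily close to $f_0e^{-k}$ as $h\downarrow0$.

Hence $\mathcal U$ contains every such $f_0e^{-k}$, and so every continuous $g$ with $0\le g\le f_0$. Every compactly supported continuous $g\ge0$ has a scaled translate below $f_0$. By closedness, $\mathcal U=C^+_{\rm tem}$.

It suffices to prove the three properties for the Lipschitz equations, using Laplace functionals for (F2), and then pass to the limit. Property (F1) follows using (21).

For (F2), we use the argument of Cox, Fleischmann and Greven [CFG]. The Lipschitz equation is a limit of finite systems of interacting diffusions, obtained by discretizing space [G, CK]. Consider the cone of bounded continuous decreasing functions on $\mathbb R_+^n$ whose second differences in all pairs of coordinate directions are nonnegative.

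The discrete heat flow preserves this cone, because it is given by a nonnegative matrix. A driftless diffusion in one coordinate also preserves it, because its semigroup preserves monotonicity and convexity in that coordinate. By Trotter's formula, the full system preserves the cone.

Thus $f\mapsto1-\mathbb Ee^{-\langle u_t^f,\varphi\rangle}$ has the properties in (F2) for continuous compactly supported $\varphi\ge0$. This holds first for compactly supported data, and then for all data by (21). Now let $\varphi\uparrow\infty$.

For (F3), let $v_i$ solve the Lipschitz equation on $J_i$ from $g_i$, with zero boundary values. It depends only on the noise in $J_i$, and has mean $P_t^{J_i}g_i$. By comparison, $\sum_iv_i\le u^{f,\epsilon}(W)$ and $v_i\le u^{g_i,\epsilon}(W_i)$. Take expectations of these nonnegative differences and apply Fatou's lemma. ∎

## 6. Proof of (B)

Suppose (B) is false for every $\varepsilon_*>0$. Then one of the following holds.

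- **Case I.** The flow of Proposition 7 exists for some $\gamma<1/2$. Put $\gamma_n=\gamma$.
- **Case II.** It exists for each term of a sequence $\gamma_n\to1/2$, possibly constant. Put $\gamma=1/2$.

The quantities $b,d,\eta,B,\mathcal D,N$ refer to $\gamma$. Let $\mathbb P_f$ be the law of the flow in Case I, and of super-Brownian motion in Case II. Property (F2) holds for $\mathbb P_f$ in both cases, since in Case II $\mathbb P_f(u_t\ne0)=1-e^{-2\|f\|_1/t}$. The constants below do not depend on $r$.

### 6.1. A functional of the extinction time

By (14), choose $T_1\ge3$ such that $\mathbb P(u_t\ne0)\le\|f\|_1/(16B)$ for all $t\ge T_1-2$. Put $T=2T_1$. For $t\in[T_1-2,T]$,
$$\mathbb P(\|u_t\|_1>1)\ge c\min(1,\|f\|_1). \tag{22}$$
This follows from (14) and the inequality
$$\|f\|_1\le\mathbb P(u_t\ne0)+\big(\mathbb E\|u_t\|_1^2\ \mathbb P(\|u_t\|_1>1)\big)^{1/2}.$$

For $t\le2$, define
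$$F(u)=\int_{T_1}^{T_1+1}\mathbf 1\{u_s\ne0\}\,ds,\qquad\pi_t(f)=\int_{T_1}^{T_1+1}\mathbb P_f(u_{s-t}\ne0)\,ds .$$
Then $\pi_t(u_t)=\mathbb E[F(u)\mid\mathcal F_t]$. By (F2), $0\le\pi_t(f+g)-\pi_t(f)\le\pi_t(g)\le\|g\|_1$. So $\pi_t$ is $1$-Lipschitz on $L^1$. There is also $c_1\in(0,1)$ with
$$\pi_t(f+g)-\pi_t(f)\ge c_1\min(1,\|g\|_1)\qquad\text{whenever }\|f\|_1\le8B. \tag{23}$$
Indeed, $\pi_t(f)\le1/2$. By the variance bound in (14), $\pi_t\ge3/4$ on functions of mass at least some constant $K$. With $k=\lceil K/\|g\|_1\rceil$, (F2) gives
$$\pi_t(f+g)-\pi_t(f)\ge\frac{\pi_t(f+kg)-\pi_t(f)}k\ge\frac1{4k}.$$

Call a pair of functions *split* if one has mass greater than $1$ and the other has mass less than $c_1/2$. This is an open condition in $L^1\times L^1$.

**Lemma 8.** *Let $X,Y$ be finite-mass solutions with exponent $\gamma$ in a common filtration, with possibly different noises. For every $\theta\in(0,1)$,*
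$$\mathbb P\big((X_T,Y_T)\text{ is split}\big)\ge c_\theta\big(\mathbb E|F(X)-F(Y)|\big)^{1/\theta}.$$

*Proof.* Let $\tau$ be the earlier of the two extinction times. Put $Z=\min(1,\|X_\tau+Y_\tau\|_1)$ if $\tau\le T_1+1$, and $Z=0$ otherwise. Apply (14) to the survivor at time $\tau$. Since $\theta b/2<1$,
$$\mathbb E|F(X)-F(Y)|\le\mathbb E\int_0^1\min(1,CZt^{-b/2})\,dt\le C_\theta\,\mathbb EZ^\theta\le C_\theta(\mathbb EZ)^\theta .$$
By (22), the pair is split at time $T$ with probability at least $c\,\mathbb EZ$. ∎

### 6.2. Choosing the correlation

Fix a small $r$ and put $\epsilon_0=r^5$. Let $W^\rho=e^{-\rho}W+\sqrt{1-e^{-2\rho}}\,W'$, where $W'$ is an independent white noise. For the flow with exponent $\gamma_n$, define
$$q_n(\rho)=\inf_{f\in\mathcal D}\mathbb P\big((u_T^f(W),u_T^f(W^\rho))\text{ is split}\big).$$

In Case II we use the following compactness fact. Any $f_n\in\mathcal D$ converge weakly, along a subsequence, to a measure $\mu$ on $[-L,L]$ with mass in $[1/4,4]$. By Lemma 1, pairs of solutions with exponent $\gamma_n$ started from $f_n$ in a common filtration are tight in $C((0,\infty);C^+_{\rm tem}\cap L^1)^2$. The same moment bounds let us pass to the limit in the martingale problems. Near time zero, they give $\mathbb E\int_0^t\langle u_s^{2\gamma_n},\chi^2\rangle ds\le C_\chi\sqrt t$ for $\chi\in C_c^\infty$. So each coordinate of a limit pair is a super-Brownian motion from $\mu$ in the joint filtration.

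Events depending on $W$ and on $W^\rho$ have covariance at most $e^{-\rho}$ in absolute value. Hence
$$q_n(\rho)\ge\inf_{f\in\mathcal D}\mathbb P(\|u_T^f\|_1>1)\,\mathbb P(\|u_T^f\|_1<c_1/2)-e^{-\rho}.$$
For large $n$, the infimum is at least a positive constant independent of $r$. This follows from (22), the choice of $T_1$ and, in Case II, compactness. So $q_n(\rho)\ge\epsilon_0$ for large $\rho$.

On the other hand, $\|u_T^f\|_1$ is a measurable function of the noise, so $q_n(\rho)\to0$ as $\rho\downarrow0$. By repeatedly halving $\rho$, we find $\rho_n>0$ and $f_n\in\mathcal D$ such that
$$q_n(2\rho_n)\ge\epsilon_0,\qquad\mathbb P\big((X_T^n,Y_T^n)\text{ is split}\big)<\epsilon_0, \tag{24}$$
where $X^n=u^{f_n}(W)$ and $Y^n=u^{f_n}(W^{\rho_n})$.

In Case I, make these choices independent of $n$ and call the pair $(X,Y)$. In Case II, let $(X,Y)$ be a subsequential limit. In both cases,
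$$\mathbb P\big((X_T,Y_T)\text{ is split}\big)\le\epsilon_0. \tag{25}$$
We will contradict (25). Let $b_n$ be the mass exponent for $\gamma_n$, and take $n$ so large that $r^{b_n}/r^b\in[0.9,1.1]$.

### 6.3. Each island gives a chance to separate

**Lemma 9.** *Let $s\le1$, $s'=s+Tr^2$ and $\pi=\pi_{s'}$. On $\{\|Y_s^n\|_1<B\}$,*
$$\mathbb P\big(|\pi(X_{s'}^n)-\pi(Y_{s'}^n)|\ge c_1r^b/8\ \big|\ \mathcal F_s\big)\ge N(Y_s^n)\,\epsilon_0/16 .$$

*Proof.* Condition on $\mathcal F_s$. Write $f=Y_s^n$, $\rho=\rho_n$ and $N=N(f)$, and assume $N\ge1$.

Let $\tilde W^\rho$ be a second copy of $W^\rho$ on $[s,s']$, conditionally independent of it given $W$. Let $\tilde Y$ be the resulting solution from $f$ at time $s'$. The pairs $(X_{s'}^n,Y_{s'}^n)$ and $(X_{s'}^n,\tilde Y)$ have the same law. By the triangle inequality, it suffices to show
$$\mathbb P\big(|\pi(Y_{s'}^n)-\pi(\tilde Y)|\ge c_1r^b/4\big)\ge N\epsilon_0/8. \tag{26}$$
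The noises $W^\rho$ and $\tilde W^\rho$ have correlation $e^{-2\rho}$.

*Decoupling.* Let $J_1,\dots,J_N$ be disjoint islands, and let $J_0$ be the interior of the complement of their union. Put $g_i=f\chi_i$. Here $\chi_i$ is a continuous cutoff that vanishes off $J_i$ and within distance $r^{1-\eta}/2$ of $\partial J_i$, and equals $1$ on $J_i$ at distance at least $r^{1-\eta}$ from $\partial J_i$.

For each $i$, take a pair of noises equal to $(W^\rho,\tilde W^\rho)$ on $J_i$, and to a fresh independent copy of this pair elsewhere. Let $(U_i,\tilde U_i)$ be the corresponding solutions from $g_i$ after time $Tr^2$. These pairs are independent, and each is exchangeable. By (F3),
$$\mathbb E\Big\|Y_{s'}^n-\sum_iU_i\Big\|_1+\mathbb E\Big\|\tilde Y-\sum_i\tilde U_i\Big\|_1\le4Nr^{20}+Ce^{-r^{-2\eta}/(8T)}\le Cr^{18}. \tag{27}$$

*Splitting one island.* For $i\ge1$, a translate of $g_i$, rescaled by $r$, belongs to $\mathcal D$. By (F1) and (24), with probability at least $\epsilon_0$, one of $U_i,\tilde U_i$ has mass greater than $r^{b_n}$ and the other has mass less than $c_1r^{b_n}/2$. Thin this event with an independent coin to an event $E_i$ of probability exactly $\epsilon_0$.

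Put $V_i=\sum_{j\ne i}U_j$ and $\tilde V_i=\sum_{j\ne i}\tilde U_j$. Let $E_i^*$ be the event that $E_i$ occurs, no other $E_j$ occurs, and $\|V_i+\tilde V_i\|_1\le8B$. These events are disjoint. By independence and Markov's inequality,
$$\mathbb P(E_i^*)\ge\epsilon_0(1-N\epsilon_0-1/4)\ge\epsilon_0/2 .$$

*Symmetrization.* We argue as in Lévy's inequality. Let
$$D=\pi(V_i+U_i)-\pi(\tilde V_i+\tilde U_i),\qquad D_i'=\pi(V_i+\tilde U_i)-\pi(\tilde V_i+U_i).$$
The variable $D$ does not depend on $i$. We have
$$D-D_i'=[\pi(V_i+U_i)-\pi(V_i+\tilde U_i)]+[\pi(\tilde V_i+U_i)-\pi(\tilde V_i+\tilde U_i)].$$
On $E_i^*$, (23) and the Lipschitz bound show that the two brackets have the same sign, and that each has size at least $c_1r^{b_n}/2$. So $\max(|D|,|D_i'|)\ge c_1r^{b_n}/2$ there.

Swapping $U_i$ and $\tilde U_i$ preserves the law and the event $E_i^*$, and exchanges $D$ with $D_i'$. Therefore
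$$\mathbb P\big(|D|\ge c_1r^{b_n}/2\big)\ge\tfrac12\sum_i\mathbb P(E_i^*)\ge N\epsilon_0/4 .$$
By (27), the left side of (26) is at least $N\epsilon_0/4-Cr^{16}\ge N\epsilon_0/8$. ∎

### 6.4. The contradiction

Apply Proposition 6 to $Y$. Averaging over the offset gives a grid of times $s_k\in(0,1]$, with spacing $Tr^2$, such that
$$\sum_k\mathbb E\big[N(Y_{s_k});\,\|Y_{s_k}\|_1<B\big]\ge cr^{-2-d+11\eta}. \tag{28}$$
Put $s_k'=s_k+Tr^2$ and
$$\alpha_k=\tfrac1{16}\epsilon_0N(Y_{s_k}^n)\mathbf 1\{\|Y_{s_k}^n\|_1<B\}.$$
Then $\sum_k\alpha_k\le Cr^{-4}\epsilon_0\le1/2$ surely.

Thin the events of Lemma 9 to events $A_k$ of conditional probability exactly $\alpha_k$. By inclusion–exclusion,
$$\mathbb P\Big(\bigcup_kA_k\Big)\ge\sum_k\mathbb E\alpha_k-\sum_j\mathbb E\Big[\mathbf 1_{A_j}\sum_{k>j}\alpha_k\Big]\ge\frac12\sum_k\mathbb E\alpha_k .$$
Now let $n\to\infty$. The events in Lemma 9 are closed, and $f\mapsto N(f)\mathbf 1\{\|f\|_1<B\}$ is lower semicontinuous. With (28), we get
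$$\mathbb P\Big(\max_k|\pi_{s_k'}(X_{s_k'})-\pi_{s_k'}(Y_{s_k'})|\ge c_1r^b/8\Big)\ge c\,\epsilon_0\,r^{-2-d+11\eta}.$$

The process $\pi_t(X_t)-\pi_t(Y_t)$ is the martingale $\mathbb E[F(X)-F(Y)\mid\mathcal F_t]$. Doob's inequality gives
$$\mathbb E|F(X)-F(Y)|\ge c\,\epsilon_0\,r^{b-2-d+11\eta}\ge c\,r^{5-\varkappa/2}.$$
Choose $\theta<1$, independently of $r$, with $(5-\varkappa/2)/\theta<5$. If $r$ was chosen small enough, Lemma 8 gives
$$\mathbb P\big((X_T,Y_T)\text{ is split}\big)\ge c\,r^{(5-\varkappa/2)/\theta}>r^5=\epsilon_0 .$$
This contradicts (25). So neither case can occur, and (B) is proved. ∎
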